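# The Phillips–Toms conjecture for solvable groups and groups of subexponential growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every free minimal action of a countably infinite virtually solvable group on a compact metrizable space has the uniform Rokhlin property and dynamical comparison. No dimension hypothesis is needed. The same holds for finitely generated groups of subexponential growth, products of two infinite amenable groups, amenable wreath products, and amenable weakly branch groups. Combined with known implications, this shows that the crossed products have stable rank one, have radius of comparison equal to half the mean dimension, and are Jiang–Su stable exactly when the mean dimension is zero. The sharp shift embedding theorem also follows.

## 1. Introduction

Abadie and Exel [AE] showed that a full Hilbert bimodule over $C(X)$ consists of a line bundle and a homeomorphism. They used this to study when two crossed products are isomorphic. The Elliott classification theorem now answers that question for simple nuclear crossed products of $C(X)$ that absorb the Jiang–Su algebra $\mathcal Z$. The problem is to recognize these from the dynamics.

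For a free minimal action of an amenable group, the Phillips–Toms conjecture predicts the exact relation
$$\operatorname{rc}(C(X)\rtimes G)=\tfrac12\operatorname{mdim}(X,G).$$
This paper concerns the dependence on the group. We work with ordinary crossed products; for a single homeomorphism twisted by a line bundle, see [FJS].

### Definitions

Throughout, a countably infinite amenable group $G$ acts freely on a nonempty compact metrizable space $X$. Write $M_G$ for the set of invariant probability measures.

A set $O$ is *$F$-free* if the sets $fO$, $f\in F$, are pairwise disjoint. A *marker set* is an open set $U$ with $GU=X$. The action has the *marker property* if it has an $F$-free marker set for every finite $F\subset G$. Free minimal actions have this property.

A *castle* is a finite family $(T_i,V_i)$, with finite *shapes* $T_i\subset G$, whose *levels* $tV_i$ $(t\in T_i)$ are pairwise disjoint. Its *fibres* are the sets $T_ix$, $x\in V_i$. Its *remainder* is the complement of the union of the levels.

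The action has the *uniform Rokhlin property* (URP) if there are open castles with arbitrarily left-invariant shapes whose remainders have arbitrarily small measure, uniformly over $M_G$.

For closed $A$ and open $B$, write $A\prec B$ if $A$ has a finite open cover whose members can be translated to disjoint subsets of $B$. The action has *comparison* if $A\prec B$ whenever $\mu(A)<\mu(B)$ for all $\mu\in M_G$.

### Previous results

- For minimal $\mathbb Z$-actions, mean dimension zero implies the small boundary property [L] and $\mathcal Z$-stability [EN1]. The Phillips–Toms conjecture for $\mathbb Z$ was proved in [O].
- For general $G$, URP and comparison imply $\operatorname{rc}\le\frac12\operatorname{mdim}$ [Ni1] and stable rank one [LN]. Building on [O], Elliott and Niu [EN2] obtained the reverse inequality from URP.
- Glasner and Liu [GL] proved almost finiteness for all free amenable actions with the topological small boundary property, in particular on finite-dimensional spaces.
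- On arbitrary spaces, the marker property was known to imply URP and comparison for $\mathbb Z^d$ [GLT, Ni2], and more generally for FC groups, that is, groups with finite conjugacy classes [N1]. Comparison alone was known for minimal actions of groups of polynomial growth [N3].

Thus URP and comparison are the missing inputs. The difficulty is that a translate of an $F$-free set need not be $F$-free. Naryshkin [N1] asked what happens for groups with an infinite conjugacy class, and suspected that markers do not suffice. The general question is recorded as open in [GuL]. To my knowledge, URP was unknown even for the discrete Heisenberg group and the lamplighter group.

### New results

**Theorem A.** *Suppose that $G$ satisfies one of the following conditions.*

*(a) It has an infinite normal subgroup that is an FC group.*

*(b) It has two commuting infinite subgroups, each with finitely many conjugates.*

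*(c) It is a restricted wreath product $\Lambda\wr\Gamma$, with $\Lambda$ nontrivial and $\Gamma$ infinite.*

*(d) It is finitely generated and has subexponential growth.*

*Then every free action of $G$ with the marker property has URP and comparison.*

Every infinite virtually solvable group satisfies (a). Indeed, take a solvable normal subgroup of finite index. The last infinite term of its derived series is normal in $G$ and has finite commutator subgroup, so it is FC. In particular, (a) covers all infinite finitely generated amenable linear groups.

Condition (b) covers products of two infinite amenable groups. It also covers amenable weakly branch groups: use the rigid stabilizers of two vertices on the same level.

**Corollary B.** *Let $G$ be as in Theorem A, let $G\curvearrowright X$ be free and minimal, and put $A=C(X)\rtimes G$.*

1. *$\operatorname{rc}(A)=\frac12\operatorname{mdim}(X,G)$ in $[0,\infty]$.*
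2. *$A$ has stable rank one.*
3. *The following are equivalent: mean dimension zero, the small boundary property, almost finiteness, and $\mathcal Z$-stability of $A$.*
4. *If $\operatorname{mdim}(X,G)<m/2$, then $X$ embeds equivariantly in $([0,1]^m)^G$.*

The algebras in (3) are therefore classified up to isomorphism by their Elliott invariants. We do not settle the case of arbitrary amenable groups.

### Method

We do not try to build towers from a single marker set. Instead, for each $k\ne e$, we construct functions with very small supports whose translates distinguish $x$ from $kx$ for every $x$. Section 3 shows that this suffices. That section follows the pattern of Naryshkin's cover reduction [N1].

The main new work is the construction of these functions. Section 4 uses small sets meeting every orbit of a normal subgroup. Section 5 uses the fact that, under subexponential growth, subgroups cut out few patterns on the conjugates of $k$. Section 6 proves comparison in case (d) by making a continuous flow acyclic and rounding it.

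The proof of Theorem A uses two external results.

**Fact 1** ([GL, Theorem E] and [K, Theorem 10.2]). A free action of a countably infinite amenable group on a zero-dimensional compact metrizable space has clopen castles with empty remainder and arbitrarily left-invariant shapes.

**Fact 2** ([N1, §3.2]). Suppose that a free action has the marker property. Suppose also that, for every marker set $U$, there are open castles with arbitrarily left-invariant shapes whose remainders $R$ satisfy $R\prec U$. Then the action has URP and comparison.

In cases (a) and (d), the instances of Fact 1 that we need already follow from [DZ, KS, N2].

We assume the marker property from now on.

## 2. Subequivalence and small sets

Write $[A]$ for the indicator function of $A$. Let $\mathbf A=(A_i)$ be a finite tuple of closed sets and $\mathbf U=(U_j)$ a finite tuple of open sets. Write $\mathbf A\prec\mathbf U$ if the $A_i$ have finite open covers such that each piece can be translated into some $U_j$, with the pieces assigned to the same $j$ having disjoint images.

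For closed tuples, write $\mathbf A\preceq\mathbf B$ if $\mathbf A\prec\mathbf U$ for every choice of open neighbourhoods $U_j\supset B_j$. Composing translations shows that $\mathbf A\preceq\mathbf B\prec\mathbf U$ implies $\mathbf A\prec\mathbf U$. In particular, $\preceq$ is transitive.

The next lemma is a variant of an observation in [N1, §3.1].

**Lemma 2.1.** *If $\sum[A_i]\le\sum[U_j]$ pointwise, then $\mathbf A\prec\mathbf U$ using only the identity element of $G$.*

*Proof.* We first show that $(A,B)$ and $(A\cup B,A\cap B)$ are equivalent under $\preceq$, without moving any point.

Given open sets $U\supset A\cup B$ and $V\supset A\cap B$, assign disjoint neighbourhoods of $A$ and $B\setminus V$ to $U$. Cover the rest of $B$ by $V$, assigned to $V$.

Conversely, let $U\supset A$ and $V\supset B$ be open. Choose disjoint open neighbourhoods of $B\setminus U$ and $A\cap B$ inside $V$, and assign them to $V$. Cover the rest of $A\cup B$ by $U$, assigned to $U$.

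Repeating this operation sorts a closed tuple with sum $a$ into the tuple of sets $\{a\ge m\}$, $m\ge1$. Hence $\sum[A_i]\le\sum[C_j]$ implies $\mathbf A\preceq\mathbf C$ without moving points. By compactness, the hypothesis provides such closed sets $C_j\subset U_j$. ∎

Let $\mathcal S$ be the set of bounded upper semicontinuous functions $X\to\{0,1,2,\dots\}$. By Lemma 2.1, the relations $a\preceq b$ and $a\prec U$ are well defined for $a,b\in\mathcal S$ and open $U$. The preorder $\preceq$ respects addition and extends the pointwise order. It satisfies $a\circ g\preceq a$ for $g\in G$. Also, $a\preceq b$ implies $\int a\,d\mu\le\int b\,d\mu$ for $\mu\in M_G$.

Let $U$ be a marker set, say $LU=X$ with $L$ finite. Choose $g$ with $L^{-1}\cap L^{-1}g=\emptyset$. Then every closed $(L^{-1}\cup L^{-1}g)$-free set $A$ satisfies
$$2[A]\prec U. \tag{1}$$
Indeed, take an open neighbourhood $O$ of $A$ with the same freeness. For $\ell\in L$, move $O\cap\ell U$ by $\ell^{-1}$ and $O\cap g^{-1}\ell U$ by $\ell^{-1}g$.

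A marker set can be shrunk to one whose closure lies in the original set. By (1), we can therefore fix marker sets $U_1,U_2,\dots$ such that $2[\overline U_{n+1}]\prec U_n$, and such that for each finite $F$ the sets $\overline U_n$ are eventually $F$-free. Define the *strong size* and the *measure size* by
$$\|a\|_s=\inf\{2^{-n}:a\prec U_n\},\qquad \|a\|_m=\sup_{\mu\in M_G}\int a\,d\mu,$$
where $\inf\emptyset=\infty$. The size of a closed set is the size of its indicator. A sequence is *null* if its sizes tend to zero.

Both sizes have the following properties.

- **(S1)** They are monotone under $\preceq$. A finite sum of null sequences is null.
- **(S2)** A closed set of size less than $\delta$ has a closed neighbourhood of size less than $\delta$.
- **(S3)** For finite $F$ and $\delta>0$, there is a continuous $\varphi:X\to[0,1]$ whose support is $F$-free and has size less than $\delta$, and such that finitely many translates of $\{\varphi=1\}$ cover $X$.

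For the measure size, (S2) follows from compactness of $M_G$. More generally, if bounded upper semicontinuous functions $f_n$ decrease to a bounded function $f$, then
$$\max_{\mu\in M_G}\int f_n\,d\mu\ \downarrow\ \max_{\mu\in M_G}\int f\,d\mu. \tag{2}$$
The other assertions follow directly from the definitions. By (1), for each marker set $U$, every $a$ of sufficiently small strong size satisfies $a\prec U$.

## 3. From small codes to castles

In this section $\|\cdot\|$ denotes either size.

A *code* is a finite tuple $\Phi=(\varphi_j)$ of continuous functions $X\to[0,1]$. Put
$$\kappa_\Phi=\sum_j[\operatorname{supp}\varphi_j],\qquad \pi_\Phi(x)=(\Phi(gx))_{g\in G}.$$
The map $\pi_\Phi$ is equivariant for the shift $(h\omega)(g)=\omega(gh)$. We call a set or function *$\Phi$-open*, *$\Phi$-closed* or *$\Phi$-continuous* if it is pulled back from such an object on $\pi_\Phi(X)$. Define the closed sets
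$$\operatorname{Fix}_\Phi(k)=\{x:\pi_\Phi(kx)=\pi_\Phi(x)\}.$$
They satisfy
$$g\operatorname{Fix}_\Phi(k)=\operatorname{Fix}_\Phi(gkg^{-1}),\qquad \operatorname{Fix}_\Phi(k)\cap\operatorname{Fix}_\Phi(l)\subset\operatorname{Fix}_\Phi(k^{-1}l). \tag{3}$$
Concatenating codes adds the functions $\kappa_\Phi$ and intersects the sets $\operatorname{Fix}_\Phi(k)$.

Call $k\ne e$ **detectable**, for the given size, if there are codes with $\operatorname{Fix}_\Phi(k)=\emptyset$ and $\|\kappa_\Phi\|$ arbitrarily small.

**Lemma 3.1.** *For each $k\ne e$ there is an integer $d$ with the following property. For any closed set $W$ and closed neighbourhood $W^+$, some code $\Psi$ satisfies $\kappa_\Psi\le d[W^+]$ and $W\cap\operatorname{Fix}_\Psi(k)=\emptyset$.*

*Consequently, $k$ is detectable if there are codes $\Phi_n$ for which both $\kappa_{\Phi_n}$ and $\operatorname{Fix}_{\Phi_n}(k)$ are null.*

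*Proof.* By freeness, cover $X$ by closed sets $C_1,\dots,C_d$ with $C_j\cap kC_j=\emptyset$. Choose $\psi_j$ supported in $W^+$, equal to $1$ on $W\cap C_j$ and to $0$ on $kC_j$.

For the last assertion, apply this to $W=\operatorname{Fix}_{\Phi_n}(k)$, use (S2), and concatenate. ∎

**Lemma 3.2.** *Let $O_1,\dots,O_q$ be a $\Phi$-open cover of $X$. There are a map $c:X\to\{1,\dots,q\}$, a function $w:X\to[0,1]$ and a closed set $Z$ such that:*

- *$x\in O_{c(x)}$ for all $x$;*
- *each function $w\cdot[\{c=i\}]$ is $\Phi$-continuous;*
- *$w=1$ outside $Z$, and $[Z]\preceq\kappa_\Phi$.*

*In particular, $c$ is locally constant outside $Z$.*

*Proof.* By compactness, there are a finite set $R\subset G$ and $\eta>0$ with the following property: any set on which all the functions $\varphi_j\circ g$, $g\in R$, oscillate by at most $\eta$ lies in some $O_i$.

For each $g\in R$, choose a finite set $P_g\subset(0,1)$ that cuts $[0,1]$ into intervals shorter than $\eta$. Choose these sets pairwise disjoint, with pairwise disjoint compact neighbourhoods $I_g\subset(0,1)$.

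Partition $X$ according to the intervals containing the numbers $\varphi_j(gx)$, assigning endpoints to the interval on their right. On each part, let $c$ be a constant $i$ such that the part lies in $O_i$.

Choose continuous $\chi_g:[0,1]\to[0,1]$ that vanish near $P_g$ and equal $1$ outside $I_g$. Put
$$w(x)=\prod_{j,g}\chi_g(\varphi_j(gx)),\qquad Z=\bigcup_{j,g}g^{-1}\varphi_j^{-1}(I_g).$$
The continuity assertion holds because $w$ vanishes near all the cuts. Finally,
$$[Z]\preceq\sum_{j,g}[\varphi_j^{-1}(I_g)]\le\kappa_\Phi. \qquad ∎$$

**Lemma 3.3.** *Let $D$ be a $\Phi$-closed set disjoint from $\operatorname{Fix}_\Phi(k)$. There are a map $c:X\to\{1,\dots,9\}$ and a closed set $Z$, with $[Z]\preceq3\kappa_\Phi$, such that $c$ is locally constant outside $Z$ and $c(kx)\ne c(x)$ for $x\in D\setminus Z$.*

*Proof.* The distance between $\pi_\Phi(x)$ and $\pi_\Phi(kx)$ is bounded away from zero on $D$. Lemma 3.2, applied to a sufficiently fine cover, therefore gives $c_0,w,Z_0$ with $c_0(kx)\ne c_0(x)$ on $D$.

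Let $\lambda_+(x)=w(x)w(kx)$ if $c_0(kx)>c_0(x)$, and let $\lambda_+(x)=0$ otherwise. Define $\lambda_-$ using the opposite inequality. These functions are $\Phi$-continuous. Put
$$h_\pm(x)=\sum_{n\ge1}\ \prod_{i=0}^{n-1}\lambda_\pm(k^ix).$$
Since $c_0$ takes finitely many values, only boundedly many terms are nonzero. Thus $h_\pm$ is $\Phi$-continuous, and
$$h_\pm(x)=\lambda_\pm(x)\bigl(1+h_\pm(kx)\bigr).$$
For $x\in D\setminus(Z_0\cup k^{-1}Z_0)$, one of the two differences $h_\pm(x)-h_\pm(kx)$ equals $1$.

Cover $\mathbb R/2\mathbb Z$ by three open arcs of length less than $1$. Pull back the nine products of arcs by $(h_+,h_-)$, and apply Lemma 3.2 to obtain $c$ and $Z_1$. Take $Z=Z_0\cup k^{-1}Z_0\cup Z_1$. ∎

The number of colours no longer depends on the code. This allows us to transfer castles from a fixed subshift.

**Lemma 3.4.** *Let $H\le G$ and let $J$ be countable. Let $\Omega\subset\{1,\dots,9\}^{J\times H}$ be closed and invariant under $(g\omega)(j,h)=\omega(j,hg)$. Suppose that a clopen castle $(T_i,B_i)$, with $T_i\subset H$, partitions $\Omega$.*

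*Let $c_{j,n}:X\to\{1,\dots,9\}$ be locally constant outside closed sets $Z_{j,n}$, where $(Z_{j,n})_n$ is null for each $j$. Put $p_n(x)(j,h)=c_{j,n}(hx)$. Suppose that, for every neighbourhood $Q$ of $\Omega$, the sets $X\setminus p_n^{-1}(Q)$ are contained in a null sequence of closed sets.*

*Then $X$ has a sequence of open castles with shapes $T_i$ and null remainders.*

*Proof.* Extend each $B_i$ to a clopen set $\widehat B_i$ in the full shift. Let $Q$ be the clopen set of points belonging to $t\widehat B_i$ for exactly one pair $(i,t)$ with $t\in T_i$. The sets
$$B_i'=\{\omega\in\widehat B_i:T_i\omega\subset Q\}$$
are the bases of a clopen castle whose levels cover a neighbourhood $Q'$ of $\Omega$.

The $B_i'$ depend on finitely many coordinates. Hence there is a null sequence of closed sets $Z_n$ such that every $V_{i,n}=p_n^{-1}(B_i')\setminus Z_n$ is open. Since $p_n$ is $H$-equivariant, $(T_i,V_{i,n})$ is a castle. Its remainder lies in
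$$(X\setminus p_n^{-1}(Q'))\cup\bigcup_iT_iZ_n.$$
Apply (S1). ∎

**Proposition 3.5.** *Let $H\le G$ be infinite, and suppose that every element of $H\setminus\{e\}$ is detectable. Then there are open castles with arbitrarily left-invariant shapes in $H$ and remainders of arbitrarily small size.*

*For $H=G$, detectability for the measure size implies URP. Detectability for the strong size implies URP and comparison.*

*Proof.* Put $J=H\setminus\{e\}$, and define $\Omega$ by the constraints
$$\omega(k,kh)\ne\omega(k,h)\qquad(k\in J,\ h\in H).$$
It is nonempty because graphs of degree at most two are $3$-colourable. The constraints with $h=e$ show that $H$ acts freely on it. Choose a castle by Fact 1.

For each $k$, apply Lemma 3.3 with $D=X$ to a sequence of codes witnessing detectability. This gives colourings $c_{k,n}$. Each individual constraint holds for $p_n(x)$ outside a null sequence of closed sets. By compactness, any neighbourhood of $\Omega$ contains all points satisfying some finite set of the constraints. So Lemma 3.4 applies.

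The last two assertions follow from the definition of URP and from Fact 2. ∎

We will also use an elementary construction for actions that need not be free. Given a finite symmetric generating set $\Sigma$, *connected* refers to the Cayley graph with edges $g\sim\sigma g$, $\sigma\in\Sigma$.

**Lemma 3.6.** *Let a group $H$ act on a compact space $Y$. Suppose that $Y$ is covered by finitely many clopen sets $O_i$, where $O_i$ is $P_i$-free for a finite set $P_i\ni e$ with $|P_i|\ge M$. Then $Y$ is partitioned by a clopen castle whose shapes contain $e$ and have at least $M$ elements.*

*If $H$ is finitely generated and the $P_i$ are connected, the shapes can be taken connected.*

*Proof.* Successively let $V_i$ consist of the points $y\in O_i$ for which $P_iy$ misses $\bigcup_{j<i}P_jV_j$. This defines a clopen castle. Every point is carried into it by an element of $\bigcup_iP_i$.

Let $\Sigma=\bigcup_iP_i$, or let $\Sigma$ be the generating set in the connected case. For a fixed $\sigma\in\Sigma$, enlarge the current castle as follows. If $y$ is outside it and $\sigma y=tv$ belongs to the fibre over $v$, add $y$ to that fibre with label $\sigma^{-1}t$. Then split the bases into finitely many clopen sets on which the new shapes are constant.

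The result is a clopen castle, and connectedness is preserved in the connected case. After finitely many passes through $\Sigma$, every point has been added. ∎

## 4. Normal subgroups and centralizers

In this section we use the strong size.

Say that $H\le G$ **has small sections** if there are closed sets $W$ of arbitrarily small size with $HW=X$. By (S2) and compactness, we may then arrange that $LW=X$ for a finite $L\subset H$.

The group $G$ has small sections by (S3). The property passes to finite-index subgroups: if $H=H_0T$ with $T$ finite, replace $W$ by $TW$.

**Lemma 4.1.** *If $k\ne e$ centralizes a subgroup $H$ with small sections, then $k$ is detectable.*

*Proof.* Apply Lemma 3.1 to a small closed set $W$ with $HW=X$. By (3), the set $\operatorname{Fix}_\Psi(k)$ is $H$-invariant. It misses $W$, so it is empty. ∎

Call $N\le G$ *uniformly infinite* if, for every $M$, there is a finite $F\subset G$ such that
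$$|N\cap gFg^{-1}|\ge M\quad\text{for all }g\in G.$$
Every infinite subgroup with finitely many conjugates is uniformly infinite.

**Proposition 4.2.** *Suppose that $N\lhd H\le G$, that $H$ has small sections, and that $N$ is uniformly infinite. Then $N$ has small sections.*

*Proof.* Choose a small closed set $C$ and a finite $L\subset H$ with $LC=X$. Put $K=|L|$. Choose a finite $F\ni e$ with $|N\cap gFg^{-1}|\ge K^2$ for all $g$.

Take $\varphi$ from (S3), with $F$-free support, and a finite set $R$ with $R\{\varphi=1\}=X$. Choose pairwise disjoint nondegenerate closed intervals $I_g\subset(0,1)$, for $g\in R$. Put
$$Z=\bigcup_{g\in R}g\varphi^{-1}(I_g),\qquad Y=X\setminus N\bigcup_{g\in R}g\varphi^{-1}(\operatorname{int}I_g).$$
Then $[Z]\preceq[\operatorname{supp}\varphi]$, and $Y$ is compact and $N$-invariant. The sets
$$Y\cap g\{\varphi\ge\max I_g\}=Y\cap g\{\varphi>\min I_g\}\qquad(g\in R)$$
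are clopen in $Y$ and cover it. The set indexed by $g$ is $(N\cap gFg^{-1})$-free. By Lemma 3.6, $Y$ is partitioned by a relatively clopen castle $(T_i,V_i)$ with $T_i\subset N$ and $|T_i|\ge K^2$.

Let $W_0$ be the closed set of base points whose fibres contain at least $K$ points of $C$. Then
$$K[W_0]\le\sum_i\sum_{t\in T_i}[V_i\cap t^{-1}C]\preceq[C].$$
Consequently, the closed set $W=L(Z\cup W_0)$ satisfies
$$[W]\preceq[C]+K[\operatorname{supp}\varphi].$$
Since $\varphi$ was chosen after $C$ and $K$, the size of $W$ can be made arbitrarily small.

Suppose that an orbit $Nx$ misses $W$. For each $\ell\in L$, the orbit $N\ell^{-1}x=\ell^{-1}Nx$ then misses $Z\cup W_0$. It therefore lies in $Y$ and is partitioned into fibres, in each of which $C$ has proportion at most $(K-1)/K^2$.

Let $P\subset N$ be a finite set, and write $P_\ell=\ell^{-1}P\ell$. The fibres meeting $P_\ell\ell^{-1}x$ lie in
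$$\Bigl(\bigcup_iT_iT_i^{-1}\Bigr)P_\ell\,\ell^{-1}x.$$
By amenability of $N$, we can choose $P$ so that, for every $\ell\in L$, the ratio of the size of this set to $|P|$ is as close to $1$ as we wish. Then
$$|Px\cap\ell C|=|P_\ell\ell^{-1}x\cap C|<|P|/K\qquad(\ell\in L).$$
This contradicts $LC=X$. Hence $NW=X$. ∎

In particular, every infinite subgroup with finitely many conjugates has small sections: take $H$ to be its normalizer.

**Proposition 4.3.** *Suppose that $N\le G$ is infinite, that it has small sections, and that all its nontrivial elements are detectable. Then every $k\ne e$ normalizing $N$ is detectable.*

*Proof.* If the centralizer of $k$ in $N$ has finite index, apply Lemma 4.1. Assume that it has infinite index.

Choose a small closed set $W$ and a finite $L\subset N$ with $LW=X$. Put $K=|L|$. Choose $P=\{a_1,\dots,a_{4K}\}\subset N$ such that the conjugates $k_i=a_ika_i^{-1}$ are distinct.

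For $i\ne j$, the element $k_i^{-1}k_j$ belongs to $N\setminus\{e\}$. By concatenation, there is a code $\Phi$, with $\kappa_\Phi$ arbitrarily small, for which all the sets $\operatorname{Fix}_\Phi(k_i^{-1}k_j)$ are empty. By (3), the set $A=\operatorname{Fix}_\Phi(k)$ is $P$-free.

Proposition 3.5 gives an open castle $(T_i,V_i)$ with arbitrarily small remainder such that $T_i\subset N$, $|PT_i|\le2|T_i|$, and $L^{-1}t\subset T_i$ for at least half of the elements $t\in T_i$. For every $x$,
$$|\{t\in T_i:tx\in A\}|\le\frac{|PT_i|}{4K}\le\frac{|T_i|}{2K}\le|\{t\in T_i:tx\in W\}|.$$
The first inequality uses $P$-freeness. For the last, each $t$ with $L^{-1}t\subset T_i$ gives some $\ell^{-1}tx\in W$, and each such point arises at most $K$ times.

Choose a small closed neighbourhood $E$ of the remainder, and compact sets $C_i\subset V_i$ with $X=E\cup\bigcup_iT_iC_i$. Then
$$[A]\preceq[E]+\sum_{i,t}[C_i\cap t^{-1}A]\le[E]+\sum_{i,t}[C_i\cap t^{-1}W]\preceq[E]+[W].$$
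Thus $\kappa_\Phi$ and $\operatorname{Fix}_\Phi(k)$ can be made arbitrarily small simultaneously. Apply Lemma 3.1. ∎

**Proof of Theorem A in cases (a)–(c).** By Propositions 3.5, 4.2 and 4.3, it suffices to find an infinite normal subgroup of $G$ all of whose nontrivial elements are detectable.

(a) The normal FC subgroup $N$ has small sections. Each of its elements centralizes a finite-index subgroup of $N$. Apply Lemma 4.1.

(b) The commuting subgroups $N_1,N_2$ have small sections. By Lemma 4.1, the nontrivial elements of $N_1$ are detectable. By Proposition 4.3, so are those of its normalizer. This normalizer has finite index in $G$, so its normal core is the required subgroup.

(c) The base group $B=\bigoplus_\Gamma\Lambda$ has small sections. An element $k\in B$ with finite support $E$ centralizes $N=\bigoplus_{\Gamma\setminus E}\Lambda$, which is normal in $B$.

Choose a nontrivial element in each of $M+|E|$ different summands. Every $G$-conjugate of $N$ contains at least $M$ of these elements. So $N$ is uniformly infinite. Proposition 4.2 and Lemma 4.1 show that every nontrivial element of $B$ is detectable. ∎

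## 5. Subexponential growth: the Rokhlin property

In this section and the next, $G$ has subexponential growth and a finite symmetric generating set $\Sigma$. Write $|g|$ for word length and $B_r$ for the ball of radius $r$. In this section we use the measure size.

**Lemma 5.1.** *For every $M$, there are open castles with arbitrarily small remainder whose shapes are connected, contain $e$, and have at least $M$ elements.*

*Proof.* Fix $F\subset G$ with $|F|=M$. Take functions $\varphi_n$ from (S3) with null, $F$-free supports. Let $\pi_n$ be the map associated to the code $(\varphi_n)$.

If $\varphi_n(x)=1$, the points $\pi_n(fx)$, $f\in F$, are distinct. Hence every orbit in $\pi_n(X)$ has at least $M$ points. By adding one neighbour at a time, we find for each $x$ a connected set $T\ni e$ of size $M$ on which $t\mapsto\pi_n(tx)$ is injective. There are finitely many possible sets $T$. By compactness, we may choose $T$ so that these points are always at least some $r_n>0$ apart.

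For each $j\in J=B_{2M}\setminus\{e\}$, apply Lemma 3.3 to
$$D=\{x:\operatorname{dist}(\pi_n(jx),\pi_n(x))\ge r_n\}.$$
This gives colourings $c_{j,n}$. For $x$ outside a null sequence of closed sets, there is then a connected $T\ni e$ of size $M$ such that the vectors $(c_{j,n}(tx))_{j\in J}$, $t\in T$, are distinct. To distinguish $t$ from $t'$, use $j=t't^{-1}$.

Let $\Omega\subset\{1,\dots,9\}^{J\times G}$ consist of the points $\omega$ satisfying the following constraint for every $g$: there is a connected $T\ni e$ of size $M$ on which $t\mapsto\omega(\cdot,tg)$ is injective.

A cylinder set prescribing an injective pattern on $T$ is $T$-free, and finitely many such sets cover $\Omega$. Lemma 3.6 partitions $\Omega$ by a castle with the required shapes. Each constraint holds for $p_n(x)$ outside a null sequence of closed sets, so Lemma 3.4 applies. ∎

**Lemma 5.2.** *Fix $k\in G$ and $0<\varepsilon<1$. Every sufficiently large finite connected set $T\ni e$ has a subset $R$, with $|R|\le\varepsilon|T|$, that has the following property. If a subgroup $H\le G$ contains none of the elements $t^{-1}kt$ with $t\in R$, then*
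$$|\{t\in T:t^{-1}kt\in H\}|<\varepsilon|T|.$$

*Proof.* Put $n=|T|$, $h_t=t^{-1}kt$ and $T_H=\{t\in T:h_t\in H\}$. We first bound the number of sets $T_H$.

Traverse a spanning tree of $T$ by a closed walk from $e$ of length less than $2n$. Order $T$ by first visits. For $t_1<\dots<t_r$, the product
$$h_{t_1}\cdots h_{t_r}=t_1^{-1}k(t_1t_2^{-1})k\cdots(t_{r-1}t_r^{-1})kt_r$$
has length at most $(2+|k|)n$.

Given $H$, choose an inclusion-minimal $I\subset T_H$ such that the $h_t$, $t\in I$, generate $\langle h_t:t\in T_H\rangle$. The set $I$ determines $T_H$.

The $2^{|I|}$ increasing products indexed by subsets of $I$ are distinct. Otherwise, after cancelling common initial factors, we could express one generator in terms of later ones. Therefore
$$|I|\le\log_2|B_{(2+|k|)n}|=o(n).$$
So the number of sets $T_H$ is at most $\sum_{i\le o(n)}\binom ni=e^{o(n)}$, uniformly in $T$.

Choose $\lfloor\varepsilon n\rfloor$ independent uniform points of $T$. They miss a given set of size at least $\varepsilon n$ with probability at most $(1-\varepsilon)^{\lfloor\varepsilon n\rfloor}$. For large $n$, a union bound gives a choice $R$ that meets every $T_H$ of size at least $\varepsilon n$. ∎

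**Proposition 5.3.** *The action has URP.*

*Proof.* Fix $k\ne e$ and $0<\varepsilon<1$. By Lemma 5.1, choose an open castle $(T_i,V_i)$ with remainder $E$ of size less than $\varepsilon$, whose shapes are large enough for Lemma 5.2. Let $R_i\subset T_i$ be the resulting subsets.

The set $W=E\cup\bigcup_iR_iV_i$ is closed, because its complement is a union of open levels. Its size is less than $2\varepsilon$. Lemma 3.1 gives a code $\Psi$ with
$$\|\kappa_\Psi\|_m<2d\varepsilon,\qquad W\cap\operatorname{Fix}_\Psi(k)=\emptyset,$$
where $d$ depends only on $k$.

For $x\in V_i$, let $H$ be the stabilizer of $\pi_\Psi(x)$. Then $tx\in\operatorname{Fix}_\Psi(k)$ exactly when $t^{-1}kt\in H$. This never happens for $t\in R_i$. By Lemma 5.2, it happens for fewer than $\varepsilon|T_i|$ elements of $T_i$.

Integrating over the bases gives $\|\operatorname{Fix}_\Psi(k)\|_m<2\varepsilon$. So $k$ is detectable by Lemma 3.1, and Proposition 3.5 applies. ∎

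## 6. Subexponential growth: comparison

Real flows are used to construct equidecompositions in the work of Marks and Unger [MU]. We need a continuous version, in which rounding has a cost.

A *flow* is a finite list $v=((g_j,v_j))_j$, where $g_j\in G\setminus\{e\}$ and $v_j\in C(X)$ is nonnegative. It sends the amount $v_j(x)$ from $x$ to $g_jx$. Define
$$\operatorname{div}v=\sum_j(v_j-v_j\circ g_j^{-1}),\qquad \operatorname{loss}v=\sum_j\min(1,v_j).$$

**Lemma 6.1.** *For every flow $v$, there are a flow $v'=((g_j,v_j'))_j$, with $v_j'\le v_j$, and a function $u\in C(X,\mathbb R)$ such that*
$$\operatorname{div}v'>\operatorname{div}v-1,\qquad v_j'(x)>0\ \Longrightarrow\ u(g_jx)<u(x)-1.$$

*Proof.* Put $\chi(t)=\min(1,\max(0,t-1))$. For $u\in C(X,\mathbb R)$, define
$$v_j^u(x)=v_j(x)\,\chi\bigl(u(x)-u(g_jx)\bigr),\qquad D(u)=\operatorname{div}v-\operatorname{div}v^u.$$
It suffices to find $u$ with $D(u)<1$.

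Let $\Lambda=2\sum_j\|v_j\|_\infty$. Then $|D(u)|\le\Lambda$. The quantity $D(u)(x)$ is $\Lambda$-Lipschitz in $u(x)$, is nondecreasing in the other values of $u$, and is unchanged when a constant is added to $u$. For $\varepsilon>0$, the map
$$u\longmapsto\frac{\Lambda u+D(u)}{\Lambda+\varepsilon}$$
is therefore order preserving, and adding a constant $c$ to $u$ adds $c\Lambda/(\Lambda+\varepsilon)$ to its value. It is thus a contraction in the supremum norm. Its fixed point satisfies $\varepsilon u=D(u)$.

Choose $\gamma>0$, independently of $\varepsilon$, such that
$$\gamma\sum_j\|v_j\|_\infty(2+|g_j|)\le\tfrac12.$$
Subexponential growth gives $S=\sum_ge^{-\gamma|g|}<\infty$. Fix $x$, and put
$$m(g)=e^{\gamma u(gx)-\gamma|g|},\qquad r_j=v_j-v_j^u.$$
If $r_j(gx)>0$, then $u(g_jgx)>u(gx)-2$, and hence $m(g_jg)\ge e^{-\gamma(2+|g_j|)}m(g)$. Summation by parts gives
$$\sum_gm(g)\,\varepsilon u(gx)=\sum_{j,g}r_j(gx)\bigl(m(g)-m(g_jg)\bigr)\le\tfrac12\sum_gm(g).$$
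Thus $\sum_gm(g)(\varepsilon u(gx)-\frac12)\le0$.

The negative terms of this sum have total absolute value at most $(\Lambda+1)Se^{\gamma/(2\varepsilon)}$. If $\varepsilon u(x)\ge1$, the term $g=e$ is at least $\frac12e^{\gamma/\varepsilon}$. For small $\varepsilon$, chosen independently of $x$, this is impossible. Hence $D(u)<1$ everywhere. ∎

**Lemma 6.2.** *Let $a,b\in\mathcal S$. If some flow satisfies $a+\operatorname{loss}v\le b+\operatorname{div}v$, then $a\preceq b$.*

*Proof.* Take $v'$ and $u$ from Lemma 6.1. For positive integers $n$, define open and closed sets
$$O_{j,n}=\{v_j'>n\},\qquad I_{j,n}=g_j\{v_j'\ge n\}.$$
Only finitely many are nonempty, and $g_jO_{j,n}\subset I_{j,n}$. Moreover,
$$\sum_n[O_{j,n}]\ge v_j'-\min(1,v_j'),\qquad \sum_n[I_{j,n}]\le v_j'\circ g_j^{-1}.$$
Since $a+\operatorname{loss}v'<b+\operatorname{div}v'+1$, integrality gives
$$a+\sum_{j,n}[I_{j,n}]\le b+\sum_{j,n}[O_{j,n}].$$

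Represent $a$ by a closed tuple $\mathbf A$. Let $\mathbf U$ be a tuple of open neighbourhoods of a tuple representing $b$. Call the entries of $(\mathbf A,(I_{j,n}))$ *sources* and the entries of $(\mathbf U,(O_{j,n}))$ *targets*.

By Lemma 2.1, there are open sets $N_{P,Q}\subset Q$, indexed by sources $P$ and targets $Q$, that cover $P$ for each fixed $P$ and are pairwise disjoint for each fixed $Q$.

Start at a point $x$ of an entry $P$ of $\mathbf A$, and choose $Q$ with $x\in N_{P,Q}$. If $Q$ is an entry of $\mathbf U$, stop. If $Q=O_{j,n}$, move to $g_jx$ and repeat with source $I_{j,n}$. Each move decreases $u$ by more than $1$, so the process stops after a bounded number of moves.

For each of the finitely many itineraries of sources and targets, the starting points satisfying its membership conditions form an open set. These sets cover the entries of $\mathbf A$. Translate each by the product of its moves.

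An endpoint and its final target determine the whole itinerary backwards, because the $N_{P,Q}$ are disjoint for fixed $Q$. Hence the images in each entry of $\mathbf U$ are disjoint. This proves $\mathbf A\prec\mathbf U$. ∎

**Proposition 6.3.** *The action has comparison.*

*Proof.* Let $A$ be closed and $B$ open, with $\mu(A)<\mu(B)$ for all $\mu\in M_G$. By (2), there are a compact set $C\subset B$, a continuous function $f$ with $0\le f\le[C]$, and $\delta>0$ such that
$$\mu(A)+(3+8|\Sigma|)\delta<\int f\,d\mu\qquad(\mu\in M_G). \tag{4}$$
We will contract the fibres of a castle to obtain a flow whose loss is bounded in advance.

*Step 1: the contraction.* By Proposition 5.3 and (S2), there are an open castle $(T_i,V_i)$ and open sets $V_i'$, with $\overline{V_i'}\subset V_i$, such that
$$E=X\setminus\bigcup_i\{s\in T_i:\Sigma s\subset T_i\}V_i'$$
has measure size less than $\delta$. After changing base levels, we may assume $e\in T_i$.

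Choose continuous $w_i:X\to[0,1]$, equal to $1$ on $V_i'$, with support $K_i\subset V_i$. For $t\ne e$, put
$$q_t=\sum_{i:\,t^{-1}\in T_i}w_i\circ t,\qquad\text{and put}\qquad q_e=1-\sum_{t\ne e}q_t.$$
This is a finite partition of unity. The supports of the $q_t$, $t\ne e$, are pairwise disjoint. Also $q_e=1$ on $\bigcup_iV_i$, and $q_{s^{-1}}=1$ on $sV_i'$ for $s\in T_i$. The positive operator
$$Qh=\sum_t(hq_t)\circ t^{-1}$$
fixes every function that vanishes outside $\bigcup_iV_i$.

*Step 2: supply and demand.* Define
$$a_0=\sum_i\sum_{s\in T_i}[K_i\cap s^{-1}A],\qquad b=\sum_i\sum_{s\in T_i}[K_i\cap s^{-1}C],$$
$$h_-=\sum_i\sum_{s\in T_i}w_i\cdot(f\circ s),\qquad \lambda=2|\Sigma|\sum_t[t(E\cap\operatorname{supp}q_t)].$$
Then $[A]\preceq a_0+[E]$, $b\preceq[C]$ and $h_-\le b$. For $\mu\in M_G$,
$$\int a_0\,d\mu\le\mu(A),\qquad \int h_-\,d\mu\ge\int f\,d\mu-\delta,\qquad \int\lambda\,d\mu\le4|\Sigma|\delta.$$
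By (2) and (4), there are continuous functions $h_0\ge a_0$ and $h_1\ge2([E]+\lambda)$, with $h_0$ vanishing outside $\bigcup_iV_i$, such that
$$h=h_0+h_1-h_-$$
has negative integral for every $\mu\in M_G$.

Some Følner average $\bar h$ of $h$ is therefore negative everywhere. Telescoping along words in $\Sigma$ gives continuous functions $f_\sigma$ with
$$h\le h-\bar h=\sum_{\sigma\in\Sigma}(f_\sigma-f_\sigma\circ\sigma^{-1}).$$
Adding constants, we may assume $f_\sigma\ge0$.

*Step 3: the flow.* Let $v$ consist of the following two families, omitting entries whose group element is $e$:
$$\Bigl(t'\sigma t^{-1},\ \bigl(f_\sigma\,q_t\,(q_{t'}\circ\sigma)\bigr)\circ t^{-1}\Bigr)_{\sigma,t,t'},\qquad (t,\ h_1q_t)_t.$$
The omitted entries do not affect divergence. The first family has divergence $Q(h-\bar h)\ge Qh$. The second has divergence $h_1-Qh_1$. Since $Q$ fixes $h_0$ and $h_-$, we obtain $\operatorname{div}v\ge h$.

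Suppose $x\notin E$, so that $x\in sV_i'$ with $\Sigma s\subset T_i$. Then $q_t(x)q_{t'}(\sigma x)\ne0$ forces $t=s^{-1}$ and $t'=(\sigma s)^{-1}$. The corresponding entry was omitted. For any $x$ and $\sigma$, at most two values of $t'$ have $q_{t'}(\sigma x)\ne0$. Hence the first family has loss at most $\lambda$.

The second family has loss at most $\min(1,h_1)$. Since $[E]+\lambda$ is integer-valued, we have $h_1-\min(1,h_1)\ge[E]+\lambda$. Therefore
$$\operatorname{div}v-\operatorname{loss}v\ge a_0+[E]-b.$$
Lemma 6.2 gives $[A]\preceq a_0+[E]\preceq b\preceq[C]$. Thus $A\prec B$. ∎

Propositions 5.3 and 6.3 prove case (d), and complete the proof of Theorem A.

## 7. Proof of Corollary B

By Theorem A, the action has URP and comparison. For free minimal actions with these two properties, the following results are known. They are collected in this form in the introduction of [N1].

- $\operatorname{rc}(A)\le\frac12\operatorname{mdim}(X,G)$ (Niu).
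- $A$ has stable rank one (Li–Niu).
- Mean dimension zero is equivalent to the small boundary property, and implies that $A$ is $\mathcal Z$-stable (Niu, with the easy direction of the equivalence due to Lindenstrauss–Weiss).

For a free minimal action with URP, [EN2, Theorem 1.2] gives $\operatorname{rc}(A)\ge\frac12\operatorname{mdim}(X,G)$. This proves (1) and (2).

A free action is almost finite exactly when it has the small boundary property and comparison [KS, Theorem 6.1]. If $A$ is $\mathcal Z$-stable, it has strict comparison [R]. Then $\operatorname{rc}(A)=0$, and the mean dimension vanishes by (1). This proves (3).

Finally, [N1] proves that a free action with URP, comparison and mean dimension less than $m/2$ embeds in $([0,1]^m)^G$. This gives (4). ∎

## References

[AE] B. Abadie, R. Exel, *Hilbert C\*-bimodules over commutative C\*-algebras and an isomorphism condition for quantum Heisenberg manifolds*, Rev. Math. Phys. 9 (1997).

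[DZ] T. Downarowicz, G. Zhang, *Symbolic extensions of amenable group actions and the comparison property*, Mem. Amer. Math. Soc. 281 (2023).

[EN1] G. A. Elliott, Z. Niu, *The C\*-algebra of a minimal homeomorphism of zero mean dimension*, Duke Math. J. 166 (2017).

[EN2] G. A. Elliott, Z. Niu, *Mean dimension and radius of comparison*, arXiv:2610.11143.

[FJS] M. Forough, J. A Jeong, K. R. Strung, *$\mathcal Z$-stability for C\*-algebras of minimal line-bundle-twisted homeomorphisms with the small boundary property*, arXiv:2511.19387.

[GL] E. Glasner, C. Liu, *Comparison and almost finiteness for actions of amenable groups*, arXiv:2609.23702.

[GLT] Y. Gutman, E. Lindenstrauss, M. Tsukamoto, *Mean dimension of $\mathbb Z^k$-actions*, Geom. Funct. Anal. 26 (2016).

[GuL] Y. Gutman, C. Liu, *Generic sharp shift embedding for amenable group actions with the uniform Rokhlin property and comparison*, arXiv:2609.31735.

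[K] D. Kerr, *Dimension, comparison, and almost finiteness*, J. Eur. Math. Soc. 22 (2020).

[KS] D. Kerr, G. Szabó, *Almost finiteness and the small boundary property*, Comm. Math. Phys. 374 (2020).

[L] E. Lindenstrauss, *Mean dimension, small entropy factors and an embedding theorem*, Publ. Math. IHÉS 89 (1999).

[LN] C. G. Li, Z. Niu, *Stable rank of $C(X)\rtimes\Gamma$*, arXiv:2008.03361.

[MU] A. Marks, S. Unger, *Borel circle squaring*, Ann. of Math. 186 (2017).

[N1] P. Naryshkin, *URP, comparison, mean dimension, and sharp shift embeddability*, arXiv:2410.01757.

[N2] P. Naryshkin, *Group extensions preserve almost finiteness*, J. Funct. Anal. 286 (2024).

[N3] P. Naryshkin, *Polynomial growth, comparison, and the small boundary property*, Adv. Math. 406 (2022).

[Ni1] Z. Niu, *Comparison radius and mean topological dimension: Rokhlin property, comparison of open sets, and subhomogeneous C\*-algebras*, J. Anal. Math. 146 (2022).

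[Ni2] Z. Niu, *Radius of comparison and mean topological dimension: $\mathbb Z^d$-actions*, Canad. J. Math., published online 2023.

[O] OpenAI, *Radius of comparison equals half the mean dimension*, preprint, September 2026.

[R] M. Rørdam, *The stable and the real rank of $\mathcal Z$-absorbing C\*-algebras*, Internat. J. Math. 15 (2004).
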